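# Rectifiable slices in every dimension, and without flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** White proved that a finite-mass flat $k$-chain over a complete normed group is rectifiable if and only if almost all of its 0-dimensional coordinate slices are atomic. We prove that, for every $m\ge0$, the mass measure of the chain is $(k+m)$-rectifiable if and only if almost all of these slices have $m$-rectifiable mass measure. We also show that the slices determine the local dimensions of the mass measure. The rectifiability theorem holds for all Ambrosio–Kirchheim currents of finite mass in complete separable metric spaces, without normality or flatness. Both versions follow from a theorem about a single measure and a single Lipschitz map.

## 1. Introduction

### Previous results

White's rectifiable slices theorem [W] concerns finite-mass flat $k$-chains in $\mathbb R^N$. Ambrosio and Kirchheim [AK, §8] independently proved it for *normal* currents in metric spaces; see also Jerrard [J]. The rectifiability theory of *flat* chains was carried to Banach and metric spaces by Ambrosio–Wenger [AW], De Pauw–Hardt [DH] and Ambrosio–Ghiraldin [AG].

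Finite-mass metric currents need not be flat, even in $\mathbb R^3$: the flat chain conjecture was disproved by Alberti, Bellettini, Marchese and Takáč [ABMT]. For general finite-mass metric $k$-currents, the best criteria I know are these.

* Tasso [T] proved rectifiability in $\mathbb R^N$ when the slices are atomic for a set of orthogonal projections of *positive measure in the Grassmannian*.
* Bate and Weigt [BW] proved rectifiability in metric spaces when the support has *finite $\mathcal H^k$ measure*. More generally, improving on Bate–Li [BL], they proved that a set $E$ with $\mathcal H^k(E)<\infty$ is rectifiable if $\mathcal H^k\llcorner E$ has $k$ independent Alberti representations.

All these criteria concern atomic slices. For slices of positive dimension, Héra, Keleti and Máthé [HKM] proved a Fubini theorem for the Hausdorff dimension of sets, modulo sets that are null on every Lipschitz graph.

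### Conventions

Throughout, $k\ge1$ and $m\ge0$ are integers, $X$ is a complete separable metric space, and measures are finite and Borel unless stated otherwise. Lebesgue measure is written $\mathcal L^n$ or $|\cdot|$.

A measure is **$n$-rectifiable** if it is absolutely continuous with respect to $\mathcal H^n$ and is concentrated on countably many Lipschitz images of compact subsets of $\mathbb R^n$. Thus 0-rectifiable means purely atomic.

Let $\Pi:X\to\mathbb R^k$ be Lipschitz and $\Pi_\#\mu\ll\mathcal L^k$. Then $\mu=\int\mu_y\,dy$ for an almost everywhere unique Borel family of measures $\mu_y$ concentrated on $\Pi^{-1}y$. These are the **slices** of $\mu$.

### New results

For flat chains we use the notation of [W]. In particular, $\mu_A$ is the mass measure of $A$.

**Theorem A.** *Let $A$ be a finite-mass flat $k$-chain in $\mathbb R^N$ over a complete normed abelian group. Let $\Pi$ range over the projections onto coordinate $k$-planes.*

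1. *$\mu_A$ is $(k+m)$-rectifiable if and only if $\mu_{A\cap\Pi^{-1}y}$ is $m$-rectifiable for every $\Pi$ and a.e. $y$.*
2. *For every $\Pi$, a.e. $y$, and $\mu_{A\cap\Pi^{-1}y}$-a.e. $p$, there is $c\ge1$ such that, for all small $r$,*
$$c^{-1}\mu_A(B(p,r/c))\le r^k\mu_{A\cap\Pi^{-1}y}(B(p,r))\le c\,\mu_A(B(p,cr)).$$
3. *Let $s\ge0$ be real. Then $\mu_A$ is concentrated on a set of $\sigma$-finite $\mathcal H^{k+s}$ measure if and only if, for every $\Pi$, almost every $\mu_{A\cap\Pi^{-1}y}$ is concentrated on a set of $\sigma$-finite $\mathcal H^s$ measure. Likewise, $\mu_A\ll\mathcal H^{k+s}$ if and only if $\mu_{A\cap\Pi^{-1}y}\ll\mathcal H^s$ for every $\Pi$ and a.e. $y$.*

White's theorem is the case $m=0$ of part 1. By part 2, the upper and lower local dimensions of $\mu_A$ exceed those of the slices by exactly $k$.

Next let $T$ be a metric $k$-current of finite mass in $X$, in the sense of [AK]. For Lipschitz $\Pi=(\pi_1,\dots,\pi_k)$, let $T\llcorner d\Pi$ be the signed measure $E\mapsto T(1_E,\pi_1,\dots,\pi_k)$. We will see that $\Pi_\#|T\llcorner d\Pi|\ll\mathcal L^k$, so there is a disintegration
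$$T\llcorner d\Pi=\int\langle T,\Pi,y\rangle\,dy .$$
These are the slices used in [T], and the usual slices when $T$ is normal.

**Theorem B.** *Let $T$ be a metric $k$-current of finite mass in $X$.*

1. *For each Lipschitz $\Pi:X\to\mathbb R^k$, the measure $|T\llcorner d\Pi|$ is $(k+m)$-rectifiable if and only if $|\langle T,\Pi,y\rangle|$ is $m$-rectifiable for a.e. $y$.*
2. *$\|T\|$ is $(k+m)$-rectifiable if and only if these conditions hold for every $\Pi$. If $X=\mathbb R^N$, it suffices to test any family of linear maps whose forms $d\pi_1\wedge\dots\wedge d\pi_k$ span $\Lambda^k\mathbb R^N$.*

For $m=0$, rectifiability of $\|T\|$ is the definition of rectifiability of $T$. So Theorem B removes normality from the Ambrosio–Kirchheim theorem.

It also contains Tasso's criterion, because the forms of a positive-measure set of projections span $\Lambda^k\mathbb R^N$, by analyticity. We need only $\binom Nk$ projections, for example the coordinate ones.

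The spanning condition is sharp when $k+m<N$. Suppose all the forms annihilate a $k$-vector $\xi\ne0$, and let $\varphi$ be a smooth bump function. All tested slices of the normal current $\varphi\,\xi\,\mathcal L^N$ vanish, but its mass measure is not $(k+m)$-rectifiable.

To state the underlying theorem, fix a Lipschitz map $\Pi:X\to\mathbb R^k$. A **fragment** is a Lipschitz map $\gamma:D_\gamma\to X$ with $D_\gamma\subset\mathbb R$ compact and nonempty. For open $U\subset\mathbb R^k$, a Borel set $E$ is **$U$-null** if
$$|\{t\in D_\gamma:\gamma(t)\in E,\ (\Pi\gamma)'(t)\in U\}|=0\quad\text{for every fragment }\gamma .$$
Rescaling time shows that $E$ is then also null for the cone $\bigcup_{a>0}aU$.

A measure **has direction $U$** if it vanishes on all $U$-null sets. Sets $U_1,\dots,U_k$ are **independent** if every choice of $v_i\in U_i$ is a basis. We call $\mu$ **$\Pi$-spanned** if $\mu$-almost all of $X$ is covered by countably many Borel sets $S$ such that $\mu\llcorner S$ has $k$ independent directions. These properties pass to restrictions of $\mu$.

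This is a null-set form of having $k$ independent Alberti representations with respect to $\Pi$, in the sense of [Ba, BW]. A measure with such representations is $\Pi$-spanned, as one sees by enlarging the cones slightly. Lemma 2 gives the converse after a countable decomposition.

**Theorem C.** *Let $\mu$ be $\Pi$-spanned, so that $\Pi_\#\mu\ll\mathcal L^k$ by Lemma 3. Then $\mu$ is $(k+m)$-rectifiable if and only if $\mu_y$ is $m$-rectifiable for a.e. $y$.*

There is no assumption on densities, doubling, or the dimension of $X$. The case $m=0$ already strengthens the Bate–Weigt theorem: by Eilenberg's inequality, a set of finite $\mathcal H^k$ measure meets almost every fibre of $\Pi$ in a finite set. We use neither their theorem nor White's rectifiable slices theorem.

The main new step is Proposition 5. White's proof uses approximate partial derivatives along coordinate lines. Here the available fragments are curved and have gaps, and we use an oscillation estimate obtained by blow-up instead.

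## 2. Preliminaries

We often use *exhaustion*: if every Borel set of positive measure contains a Borel subset of positive measure with a given property, then countably many such subsets cover almost everything.

Lemmas 1 and 2 are versions of standard facts about Alberti representations [Ba, AM].

**Lemma 1.** *Suppose $\mu\neq0$ has direction $U=\bigcup_{j\in\mathbb N}U_j$, with each $U_j$ open. Then some nonzero restriction of $\mu$ has direction $U_j$ for some $j$.*

*Proof.* Let $N_j$ be a $U_j$-null set of maximal measure. Then $\mu\llcorner(X\setminus N_j)$ has direction $U_j$. The set $\bigcap_jN_j$ is $U$-null, hence $\mu$-null, so one of these restrictions is nonzero. ∎

Let $K\subset X$ be compact, $C\subset\mathbb R^k$ a closed ball, and $L\ge1$. Let $\Gamma(K,C,L)$ consist of the $L$-Lipschitz fragments $\gamma:D_\gamma\to K$ such that $D_\gamma\subset[0,1]$ and all difference quotients of $\Pi\gamma$ lie in $C$. This space is compact in the Hausdorff distance between graphs. For a probability measure $P$ on it, put
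$$\nu_P=\int\gamma_\#(\mathcal L^1\llcorner D_\gamma)\,dP(\gamma).$$

**Lemma 2.** *Suppose $\mu\ne0$ is concentrated on $K$ and has direction $U$. Then there are $C\subset U$, $L$, $P$, and a Borel set $S\subset K$ such that $\mu(S)>0$ and $\mu\llcorner S\ll\nu_P$.*

*Proof.* We use Rainwater's lemma [Ru, §9.4]: if $\mu$ is singular to each member of a weak\* compact convex set of positive measures on $K$, then $\mu$ is concentrated on a Borel set that is null for all of them.

For continuous $f\ge0$, the function $\gamma\mapsto\int_{D_\gamma}f(\gamma(t))\,dt$ is upper semicontinuous on $\Gamma(K,C,L)$, by Fatou's lemma. So is $P\mapsto\int f\,d\nu_P$. Hence, for fixed $C$ and $L$, the convex set
$$\{\lambda:0\le\lambda\le\nu_P\text{ for some }P\}$$
is weak\* compact.

If the conclusion fails, $\mu$ is singular to every $\nu_P$. Apply Rainwater's lemma for all rational balls $C\subset U$ and integers $L$. We get a Borel set $E\subset K$ of full measure with $|\gamma^{-1}E|=0$ for every $\gamma$ in each of these spaces.

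The set $E$ is $U$-null. Otherwise some fragment satisfies $\gamma(t)\in E$ and $(\Pi\gamma)'(t)\in U$ on a set of positive measure. On a suitable small compact subset of positive measure, all difference quotients of $\Pi\gamma$ lie in one rational ball $C\subset U$. After a time translation, this contradicts the choice of $E$. Thus $\mu(E)=0$, which is absurd. ∎

**Lemma 3.** *If $\mu$ is $\Pi$-spanned, then $\Pi_\#\mu\ll\mathcal L^k$.*

*Proof.* Apply Lemma 2 successively to $k$ independent directions. Every set of positive measure then contains a set $S$ of positive measure such that $\Pi_\#(\mu\llcorner S)\ll\Pi_\#\nu_{P_i}$ for $i=1,\dots,k$. The fragments $\Pi\gamma$ are bi-Lipschitz, with derivatives in independent balls. They give $k$ independent Alberti representations of $\Pi_\#(\mu\llcorner S)$.

By the theorem of De Philippis and Rindler ([DR]; see [DMR] for this form), a measure on $\mathbb R^k$ with $k$ independent Alberti representations is absolutely continuous. Conclude by exhaustion. ∎

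The next lemma is a simple case of a compactness argument of Allard [Al] and of [DR]. Write $B_r=B(0,r)\subset\mathbb R^k$.

**Lemma 4.** *Let $H_j:B_3\to[0,1]$ be measurable. Suppose that*
$$\partial_aH_j=\operatorname{div}R_{j,a}+S_{j,a}\quad\text{in }B_3,\qquad a=1,\dots,k,$$
*where $R_{j,a}$ and $S_{j,a}$ are vector and signed measures whose total variations tend to $0$. Then a subsequence of $H_j$ converges in $L^1(B_1)$ to a constant.*

*Proof.* Mollifying at sufficiently small scales, we may assume that everything is smooth on $B_2$. Choose $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Then
$$\partial_a(\zeta H_j)=\operatorname{div}(\zeta R_{j,a})+S'_{j,a},$$
where $S'_{j,a}$ is supported in $B_2$ and bounded in $L^1$. If $\mathcal E$ is the fundamental solution of the Laplacian, then
$$\zeta H_j=\sum_a\partial_a\mathcal E*\operatorname{div}(\zeta R_{j,a})+\sum_a\partial_a\mathcal E*S'_{j,a}.$$
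The first sum tends to $0$ in measure, by the weak $(1,1)$ inequality for second-order Riesz transforms. The second is precompact in $L^1(B_1)$ by the Kolmogorov–Riesz criterion, because $\nabla\mathcal E\in L^1_{\rm loc}$.

So a subsequence of $H_j$ converges in measure on $B_1$. Being bounded, it converges in $L^1(B_1)$. The limit has zero distributional gradient. ∎

## 3. Atomic slices

**Proposition 5.** *If $\mu$ is $\Pi$-spanned and almost every $\mu_y$ is purely atomic, then $\mu$ is $k$-rectifiable.*

*Proof.* Lemma 3 gives $\mu\ll\mathcal H^k$. The hypotheses pass to restrictions. By exhaustion, it suffices to assume $\mu\ne0$ and find a nonzero rectifiable restriction.

**Step 1: reduction to a graph** (compare [W, §4]). For $O$ in a countable base of $X$, consider the Borel set
$$\{p\in O:\ \mu_{\Pi p}(\{p\})>\tfrac12\mu_{\Pi p}(O)\}.$$
These sets cover $\mu$-almost everything, and $\Pi$ is injective on each. Hence there is a compact set $K$ with $\mu(K)>0$ such that $\Pi|K$ is injective and $\mu\llcorner K$ has $k$ independent directions. Put $F=\Pi(K)$. The inverse $\Phi:F\to K$ of $\Pi|K$ is continuous.

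Apply Lemma 2 successively to the $k$ directions. We obtain independent closed balls $C_i$, a number $L\ge1$, probability measures $P_i$ on $\Gamma(K,C_i,L)$, and $S\subset K$, with
$$\mu(S)>0,\qquad \mu\llcorner S\ll\nu_{P_i}\quad(i=1,\dots,k).$$

**Step 2: good points.** Extend each $\Pi\gamma$ to $\bar\gamma:\mathbb R\to\mathbb R^k$, affinely on the bounded components of $\mathbb R\setminus D_\gamma$ and constantly on the unbounded ones. Then $|\bar\gamma'|\le L':=L\operatorname{Lip}\Pi$, and $\bar\gamma(t)$ is continuous in $(\gamma,t)$. Define measures on $\mathbb R^k$ by
$$\omega_i=\Pi_\#\nu_{P_i},\qquad V_i=\int\bar\gamma_\#(\bar\gamma'\,\mathcal L^1\llcorner D_\gamma)\,dP_i(\gamma),$$
$$\beta_\rho=\sum_i\int\bar\gamma_\#\big(\mathcal L^1\llcorner\{t:0<\operatorname{dist}(t,D_\gamma)\le\rho\}\big)\,dP_i(\gamma).$$

For $\Pi_\#(\mu\llcorner S)$-a.e. $y\in F$, the following hold.

* **(G1)** The point $y$ is a density point of $F$, and $\omega_i(B(y,r))=O(r^k)$ for each $i$.
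* **(G2)** There is a basis $v_1,\dots,v_k$ with $|V_i-v_i\mathcal L^k|(B(y,r))=o(r^k)$ for each $i$.
* **(G3)** $\lim_{\rho\to0}\limsup_{r\to0}r^{-k}\beta_\rho(B(y,r))=0$.

To check this, recall that $\Pi_\#\mu\ll\mathcal L^k$ and use Lebesgue's differentiation theorem. This gives (G1).

For (G2), convexity gives $V_i=w_i\omega_i$ with $w_i$ taking values in $C_i$. Let $\theta_i$ be the density of the absolutely continuous part of $\omega_i$. It is positive $\Pi_\#(\mu\llcorner S)$-a.e., because that measure is absolutely continuous with respect to both $\omega_i$ and $\mathcal L^k$. Take $v_i=\theta_i(y)w_i(y)$.

For (G3), the measures $\beta_\rho$ decrease as $\rho\downarrow0$. Their masses tend to $0$ because each $D_\gamma$ is closed. So the Lebesgue densities of $\beta_{1/n}$ decrease to $0$ almost everywhere.

Fix a point $y$ satisfying (G1)–(G3). Put
$$\eta=2^{-k-3},\qquad u(z)=d(\Phi z,\Phi y),\qquad F(r)=F\cap B(y,r).$$

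**Step 3: an oscillation estimate.** We claim that there are $\Lambda,r_0>0$ such that, for all $r\le r_0$ and $a\in\mathbb R$,
$$\min\big\{|F(r)\cap\{u\le a\}|,\ |F(r)\cap\{u\ge a+\Lambda r\}|\big\}<\eta|B_r|. \tag{1}$$

Otherwise, for each $j$, (1) fails with $\Lambda=j$, some $r_j\le j^{-2}$, and some $a_j$. Put $\rho_j=jr_j$, so that $\rho_j\to0$. Define
$$f_j(p)=\min\{1,(d(p,\Phi y)-a_j)^+/\rho_j\}.$$
Let $h_j=f_j\circ\Phi$ on $F$ and $h_j=0$ elsewhere, and let $H_j(z)=h_j(y+r_jz)$. Then
$$|B_1\cap\{H_j=0\}|\ge\eta|B_1|,\qquad |B_1\cap\{H_j=1\}|\ge\eta|B_1|. \tag{2}$$

For $\gamma\in\Gamma(K,C_i,L)$ and $t\in\mathbb R$, set
$$f_{j,\gamma}(t)=\max_{s\in D_\gamma}\big(f_j(\gamma(s))-L|t-s|/\rho_j\big)^+ .$$
This function takes values in $[0,1]$, is continuous in $(\gamma,t)$, and is $L/\rho_j$-Lipschitz in $t$. It vanishes when $\operatorname{dist}(t,D_\gamma)\ge\rho_j$. For $t\in D_\gamma$, injectivity of $\Pi|K$ gives
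$$f_{j,\gamma}(t)=f_j(\gamma(t))=h_j(\bar\gamma(t)).$$
Therefore the vector measures
$$T_{ij}=\int\bar\gamma_\#(f_{j,\gamma}\,\bar\gamma'\,\mathcal L^1)\,dP_i(\gamma)$$
satisfy
$$|T_{ij}-h_jV_i|\le L'\beta_{\rho_j},\qquad |\operatorname{div}T_{ij}|\le\frac L{\rho_j}(\omega_i+\beta_{\rho_j}). \tag{3}$$
The second inequality follows from $\int f_{j,\gamma}\,(\varphi\circ\bar\gamma)'\,dt=-\int f_{j,\gamma}'\,\varphi\circ\bar\gamma\,dt$ for test functions $\varphi$.

Rescale by $\tilde T_{ij}(E)=r_j^{-k}T_{ij}(y+r_jE)$. By (G3) and monotonicity in $\rho$, we have $\beta_{\rho_j}(B(y,3r_j))=o(r_j^k)$. So (3), (G1) and (G2) give
$$|\tilde T_{ij}-H_jv_i\mathcal L^k|(B_3)\to0,\qquad |\operatorname{div}\tilde T_{ij}|(B_3)=O(r_j/\rho_j)=O(1/j).$$
Now write
$$\partial_{v_i}H_j=\operatorname{div}(H_jv_i\mathcal L^k-\tilde T_{ij})+\operatorname{div}\tilde T_{ij}.$$
Since the $v_i$ form a basis, Lemma 4 applies. Its conclusion contradicts (2). This proves (1).

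**Step 4: summing over scales.** Decrease $r_0$ so that $|F(r)|\ge(1-\eta)|B_r|$ for $r\le r_0$. Let $a(r)$ be the least $a$ such that
$$|F(r)\cap\{u\le a\}|\ge(1-2\eta)|B_r|.$$
The set $F(r)\cap\{u\le a(r/2)\}$ has measure at least $(1-2\eta)2^{-k}|B_r|\ge\eta|B_r|$. Applying (1) with $a=a(r/2)$ therefore gives
$$a(r)\le a(r/2)+\Lambda r.$$
Continuity of $\Phi$ gives $a(r)\to0$ as $r\to0$. Iterating, we obtain $a(r)\le2\Lambda r$.

Hence every point satisfying (G1)–(G3) lies, for some positive integer $q$, in
$$F_q=\Big\{y\in F:\ |\{z\in F\cap B(y,r):d(\Phi z,\Phi y)\le qr\}|\ge(1-2\eta)|B_r|\ \text{ for all }r\le1/q\Big\}.$$

Let $y,y'\in F_q$ with $0<r=|y-y'|\le1/q$. The intersection $B(y,r)\cap B(y',r)$ has measure at least $2^{-k}|B_r|=8\eta|B_r|$. So it contains a point $z\in F$ such that $\Phi z$ is within $qr$ of both $\Phi y$ and $\Phi y'$. Thus
$$d(\Phi y,\Phi y')\le2q|y-y'|.$$
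Since $\Phi$ is bounded and continuous, it is Lipschitz on $\overline{F_q}$. The measure $\mu\llcorner S$ is concentrated on $\bigcup_q\Phi(\overline{F_q})$, so it is rectifiable. ∎

## 4. Proof of Theorem C

We use two facts about metric differentiation. Fix a dense sequence $(x_j)$ in $X$, and put $\varphi_j=d(\cdot,x_j)$.

* For $n\ge1$, an $n$-rectifiable measure is concentrated on countably many sets $h(D)$, with $D\subset\mathbb R^n$ compact and $h$ bi-Lipschitz [K].
* For such an $h$, at a.e. $x\in D$, the metric differential of $h$ is a norm and equals $v\mapsto\sup_j|\nabla(\varphi_j\circ h)(x)\cdot v|$. This is [AK2, Theorem 3.5], applied to the Kuratowski embedding in $\ell^\infty$. In particular, these gradients span $\mathbb R^n$.

For $m\ge1$, let $\Psi$ be the countable family of maps $(\varphi_{j_1},\dots,\varphi_{j_m})$.

**Lemma 6.** *Let $\lambda$ be $m$-rectifiable, where $m\ge1$.*

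1. *If $\lambda\neq0$, then $\psi_\#\lambda$ is not singular for some $\psi\in\Psi$.*
2. *If $\psi\in\Psi$ and $\psi_\#\lambda\ll\mathcal L^m$, then $\lambda$ is concentrated on countably many compact sets on each of which $\psi$ is bi-Lipschitz.*

*Proof.* Work on one piece $h(D)$. The set where $\psi\circ h$ has nonzero Jacobian is a countable union of Borel sets on which it is bi-Lipschitz [F, 3.2.2]. The rest of $D$ has null image, by the area formula. With inner regularity, this proves part 2.

At almost every point of $D$, some $\psi\in\Psi$ gives a nonzero Jacobian. So some $\psi$ is bi-Lipschitz on a set of positive $\lambda$-measure. Since $\lambda\ll\mathcal H^m$, part 1 follows. ∎

### Rectifiable slices imply rectifiability

By Proposition 5, we may assume $m\ge1$. By exhaustion, it suffices to find a nonzero rectifiable restriction of $\mu\ne0$. We will add $m$ coordinates to $\Pi$ and apply Proposition 5 in dimension $k+m$.

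There is $\psi\in\Psi$ such that $(\Pi,\psi)_\#\mu$ is not singular. Otherwise, by Fubini's theorem, for a.e. $y$ all the measures $\psi_\#\mu_y$ would be singular, and Lemma 6 would give $\mu_y=0$.

Put $\tilde\Pi=(\Pi,\psi)$. Passing to a nonzero restriction, assume $\tilde\Pi_\#\mu\ll\mathcal L^{k+m}$. Let $\mu_{(y,z)}$ be the slices by $\tilde\Pi$. By uniqueness of disintegration,
$$\mu_y=\int\mu_{(y,z)}\,dz\qquad\text{for a.e. }y.$$
In particular, $\psi_\#\mu_y\ll\mathcal L^m$. By Lemma 6, almost every $\mu_y$ is concentrated on countably many compact sets $R\subset\Pi^{-1}y$ on which $\psi$ is bi-Lipschitz. We need no measurable choice of these sets.

For a.e. $y$ and then a.e. $z$, it follows that $\mu_{(y,z)}$ is concentrated on a countable set. The set of $(y,z)$ for which $\mu_{(y,z)}$ is purely atomic is Borel. Hence almost all slices by $\tilde\Pi$ are purely atomic.

Next let $1\le j\le m$, and let $W$ be an open set containing $e_{k+j}$. We claim that $\mu$ has direction $W$ with respect to $\tilde\Pi$. Let $E$ be $W$-null, and let $R$ be one of the sets above. Each map
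$$t\mapsto(\psi|R)^{-1}(z+te_j),$$
if its domain is nonempty, is a fragment along which $\tilde\Pi$ has derivative $e_{k+j}$. Fubini's theorem gives $|\psi(R\cap E)|=0$, so $\mu_y(R\cap E)=0$. Thus $\mu(E)=0$, proving the claim.

After a further restriction, $\mu$ has independent directions $U_1,\dots,U_k$ with respect to $\Pi$. So it has directions $U_i\times\mathbb R^m$ with respect to $\tilde\Pi$. By Lemma 1, after restricting again, it has directions $W_1,\dots,W_k$, where $W_i$ is an open ball with closure in $U_i\times\mathbb R^m$.

The determinant $\det(w_1,\dots,w_k,e_{k+1},\dots,e_{k+m})$ does not vanish on the compact set $\prod_i\overline{W_i}$. Hence sufficiently small balls $W_{k+j}$ about $e_{k+j}$ make $W_1,\dots,W_{k+m}$ independent. Our nonzero restriction is therefore $\tilde\Pi$-spanned, and it is $(k+m)$-rectifiable by Proposition 5.

### Rectifiability implies rectifiable slices

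After a countable decomposition, we may assume that $\mu$ has independent directions $U_1,\dots,U_k$ and that
$$\mu=h_\#(w\,\mathcal L^{k+m}\llcorner D),$$
with $D$ compact and $h$ bi-Lipschitz. Extend $\Pi\circ h$ to a Lipschitz map $g:\mathbb R^{k+m}\to\mathbb R^k$.

Let $Z_i$ be the Borel set of $x\in D$ at which $g$ is differentiable and the image of $Dg(x)$ misses $U_i$. Applying the chain rule to $h^{-1}\circ\gamma$ on $\gamma^{-1}(h(D))$ shows that $h(Z_i)$ is $U_i$-null. It is therefore $\mu$-null.

If $\operatorname{rank}Dg(x)<k$, independence forces $x$ to lie in some $Z_i$. So the coarea factor $Jg$ is positive a.e. on $D\cap\{w>0\}$. The coarea formula (the area formula if $m=0$) gives
$$\mu_y=h_\#\Big(\frac w{Jg}\,\mathcal H^m\llcorner\big(D\cap\{Jg>0\}\cap g^{-1}y\big)\Big).$$
Almost every level set of $g$ is countably $\mathcal H^m$-rectifiable [F, 3.2.15], and is countable if $m=0$. Hence almost every $\mu_y$ is $m$-rectifiable. ∎

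## 5. An approximation lemma

To apply Theorem C we must produce directions. We use a discrete version of the width functions of Alberti–Csörnyei–Preiss [ACP]; compare [Ba, AM, S].

**Lemma 7.** *Let $Y$ be a compact metric space and $\Pi=(\pi,\hat\pi):Y\to\mathbb R\times\mathbb R^{k-1}$ a Lipschitz map. Let $U\ni e_1$ be open, and let $K\subset Y$ be nonempty, compact and $U$-null. Choose $\kappa>0$ such that $(1,w)\in U$ whenever $|w|\le1/\kappa$. Fix $\delta>0$ and put*
$$\varrho(p,q)=\delta\,d(p,q)+\kappa|\hat\pi(p)-\hat\pi(q)|.$$
*Then there are uniformly Lipschitz functions $g_s:Y\to\mathbb R$, $s>0$, such that $g_s\to\pi$ uniformly as $s\to0$, and*
$$|g_s(p)-g_s(q)|\le\varrho(p,q)$$
*whenever $d(p,q)$, $\operatorname{dist}(p,K)$ and $\operatorname{dist}(q,K)$ are all at most $s$.*

*Proof.* Call such a pair *short*. Put $c_s(p,q)=\varrho(p,q)$ for short pairs, and $c_s(p,q)=\varrho(p,q)+|\pi(p)-\pi(q)|$ for all other pairs. Define
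$$g_s(q)=\inf\Big\{\pi(p_0)+\sum_{i=1}^lc_s(p_{i-1},p_i):\ l\ge0,\ p_0,\dots,p_l\in Y,\ p_l=q\Big\}.$$
Then $\min\pi\le g_s\le\pi$ and $|g_s(p)-g_s(q)|\le c_s(p,q)$. Only the convergence remains to be proved.

Call $\pi(p_i)-\pi(p_{i-1})-c_s(p_{i-1},p_i)$ the *gain* of a step. A step that is not short has nonpositive gain. If convergence fails, there are $\varepsilon>0$ and $s_n\to0$, and for each $n$ a finite sequence $(p_i)$ with total gain at least $\varepsilon$.

Put $t_i=\sum_{j\le i}\varrho(p_{j-1},p_j)$. Since the total gain is positive, these times lie in $[0,\max\pi-\min\pi]$. The total gain between indices $i<i'$ is at most
$$\pi(p_{i'})-\pi(p_i)-(t_{i'}-t_i). \tag{4}$$

Let $G_n$ be the nonempty set of pairs $(t_i,p_i)$ for which the index $i$ begins or ends a short step. Along a subsequence, $G_n$ converges in the Hausdorff distance. Since $\varrho(p_i,p_{i'})\le|t_i-t_{i'}|$, the limit is the graph of a fragment $\gamma:D\to K$ that is $1$-Lipschitz for $\varrho$. In particular, $|(\hat\pi\gamma)'|\le1/\kappa$ a.e.

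Remove finitely many gaps of $D$ from $[\min D,\max D]$, leaving disjoint closed intervals $[a_l,b_l]$. For large $n$, the set $G_n$ splits into corresponding clusters. Their first and last elements converge to $(a_l,\gamma(a_l))$ and $(b_l,\gamma(b_l))$.

The $\varrho$-lengths of short steps tend to $0$, so for large $n$ each short step has both ends in one cluster. Apply (4) from the first to the last index of each cluster, and discard the remaining steps, which are not short. In the limit,
$$\varepsilon\le\sum_l\big(\pi\gamma(b_l)-\pi\gamma(a_l)-(b_l-a_l)\big).$$
Exhausting the gaps of $D$ gives $\varepsilon\le\int_D((\pi\gamma)'-1)\,dt$.

So $(\pi\gamma)'>1$ on a set of positive measure. Almost everywhere on that set, $(\Pi\gamma)'$ is a positive multiple of a vector in $U$. This contradicts the $U$-nullity of $K$. ∎

## 6. Metric currents

We use the following properties from [AK, Theorem 3.5], valid for a bounded Borel first argument $f$.

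* $T(f,\pi_1,\dots,\pi_k)$ is alternating in the $\pi_i$ and satisfies the chain rule.
* It is continuous under pointwise convergence of the $\pi_i$ with bounded Lipschitz constants.
* It is local: it depends only on the restrictions of the $\pi_i$ to $\{f\ne0\}$.

Schioppa [S] proved that $\|T\|$ has $k$ independent Alberti representations. We need a version with prescribed $\Pi$, which we prove by his method.

**Lemma 8.** *The measure $|T\llcorner d\Pi|$ has direction $U$ for every open $U$ containing one of $e_1,\dots,e_k$. In particular, it is $\Pi$-spanned.*

*Proof.* By alternation, assume $e_1\in U$, and write $\Pi=(\pi,\hat\pi)$. By inner regularity, it suffices to show that $T(1_K,\pi,\hat\pi)=0$ for every compact $U$-null set $K$.

Fix $\delta>0$ and apply Lemma 7 with $Y=K$. Extend $g_s-\pi$ to $X$, preserving its Lipschitz constant and supremum norm. By continuity,
$$T(1_K,g_s,\hat\pi)\to T(1_K,\pi,\hat\pi).$$

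Partition $K$ into finitely many Borel sets of diameter at most $s$. Let $E$ be one of them, and let $(p_l)$ be dense in $E$. On $E$ we have $g_s=\inf_lu_l$, where $u_l=g_s(p_l)+\varrho(\cdot,p_l)$.

The chain rule and smooth approximation give $T(f,\varphi\circ\hat\pi,\hat\pi)=0$ for every Lipschitz $\varphi$. Hence, with $c=\prod_{i\ge2}\operatorname{Lip}\pi_i$,
$$|T(1_{E'},u_l,\hat\pi)|=|T(1_{E'},\delta\,d(\cdot,p_l),\hat\pi)|\le c\,\delta\,\|T\|(E')$$
for every Borel set $E'$.

Partition $E$ according to which function attains $\min_{l\le n}u_l$, use locality, and let $n\to\infty$. This gives $|T(1_E,g_s,\hat\pi)|\le c\,\delta\,\|T\|(E)$. Sum over $E$, then let $s\to0$, and finally let $\delta\to0$. ∎

**Proof of Theorem B.** Lemmas 8 and 3 show that the slices exist. The slices of $|T\llcorner d\Pi|$ are $|\langle T,\Pi,y\rangle|$, so part 1 follows from Theorem C.

We always have $|T\llcorner d\Pi|\ll\|T\|$. Conversely, if $|T\llcorner d\Pi|(E)=0$ for all $\Pi$, then $\|T\|(E)=0$ by minimality of the mass measure.

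In $\mathbb R^N$, a spanning linear family is enough for this implication. Indeed, multilinearity and alternation give the vanishing for all coordinate projections. The chain rule [AK, §11] then gives it for smooth Lipschitz maps, and continuity gives it for all Lipschitz maps.

Thus every set of positive $\|T\|$-measure contains a set of positive measure on which $\|T\|$ is equivalent to one of the tested measures. Exhaustion proves part 2. ∎

## 7. Flat chains

We use the following facts from [W]. Here $\mathcal F$ is the flat norm and $\mathbf M$ is mass.

* **(W1)** [W, 2.1, 2.2] The sum of coefficients extends to a homomorphism $\chi$ on flat 0-chains, with $|\chi(Z)|\le\mathcal F(Z)$. If $Z$ has finite mass, then $E\mapsto\chi(Z\llcorner E)$ is a group-valued measure with total variation measure $\mu_Z$.
* **(W2)** [W, 3.1] We have $\int\mathbf M(A\cap\Pi^{-1}y)\,dy\le\mathbf M(A)$, and likewise for $\mathcal F$. Almost everywhere, slicing commutes with restriction to a given Borel set, and it can be iterated up to sign.
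* **(W3)** [W, 3.2] A flat chain vanishes if almost all of its 0-dimensional coordinate slices vanish.

We also use the following fact from [Fl, §4], recalled in [W, §5.1]. A finite-mass chain $A$ has polyhedral approximations $Q_l$ with $\sum\mathcal F(Q_l-A)<\infty$ and $\mathbf M(Q_l)\to\mathbf M(A)$, and then $\mu_{Q_l}\to\mu_A$ weakly. As in [W], chains are compactly supported, and the $Q_l$ lie in a fixed cube.

For a coordinate projection $\Pi$, define
$$\sigma^\Pi(E)=\int\mu_{A\cap\Pi^{-1}y}(E)\,dy=\int\mathbf M\big((A\llcorner E)\cap\Pi^{-1}y\big)\,dy .$$
The slices of $\sigma^\Pi$ are the measures $\mu_{A\cap\Pi^{-1}y}$. By (W2) and (W3),
$$\sigma^\Pi\le\mu_A\ll\sum_{\Pi'}\sigma^{\Pi'}, \tag{5}$$
where the sum runs over all coordinate projections.

**Lemma 9.** *If $A$ is a finite-mass flat 1-chain and $\pi$ is a coordinate function, then $\sigma^\pi$ has direction $(0,\infty)$ with respect to $\pi$.*

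*Proof.* Let $K$ be compact and $(0,\infty)$-null. We first show that
$$\chi\big((A\llcorner K)\cap\pi^{-1}t\big)=0\quad\text{for a.e. }t. \tag{6}$$
For this we may assume $A=A\llcorner K\neq0$. Choose $Q_l$ as above, in a cube $Y\supset K$. Fix $\delta>0$ and take $g_s$ from Lemma 7. Here $\varrho=\delta d$, and $\operatorname{Lip}g_s\le c$ with $c$ independent of $s$.

For a polyhedral 1-chain $Q$ and a Lipschitz function $g$, put
$$I(Q,g)=\int\big|\chi\big((\partial Q)\llcorner\{g>t\}\big)\big|\,dt .$$
This is subadditive in $Q$ and depends only on $\partial Q$. For a segment with coefficient $a$, we have $I(a[p,q],g)=|a|\,|g(p)-g(q)|$. Consequently
$$I(Q,g)\le\operatorname{Lip}(g)\,\mathcal F(Q).$$
Directly from the definition,
$$I(Q,\pi)\le I(Q,g)+\|g-\pi\|_\infty\mathbf M(\partial Q).$$
Subdividing $Q$ into nonoverlapping segments of length at most $s/2$ also gives
$$I(Q,g_s)\le\delta\,\mathbf M(Q)+c\,\mu_Q\{\operatorname{dist}(\cdot,K)\ge s/2\}.$$

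Combining these inequalities,
$$I(Q_n,\pi)\le\|g_s-\pi\|_\infty\mathbf M(\partial Q_n)+c\,\mathcal F(Q_n-Q_l)+\delta\,\mathbf M(Q_l)+c\,\mu_{Q_l}\{\operatorname{dist}(\cdot,K)\ge s/2\}.$$
Let $l\to\infty$. The last term tends to $0$, since the set in it is closed and $\mu_A$-null. Then let $s\to0$, to obtain
$$I(Q_n,\pi)\le c\,\mathcal F(Q_n-A)+\delta\,\mathbf M(A).$$

For a.e. $t$, we have $\chi(Q\cap\pi^{-1}t)=\pm\chi((\partial Q)\llcorner\{\pi>t\})$ with a fixed sign, as one checks on segments. So (W1) and (W2) give
$$\int|\chi(A\cap\pi^{-1}t)|\,dt\le(c+1)\,\mathcal F(Q_n-A)+\delta\,\mathbf M(A).$$
Letting $n\to\infty$ and then $\delta\to0$ proves (6).

Now apply (6) to $K\cap R$ for every closed rational box $R$. For a.e. $t$, the group-valued measure of the chain $(A\cap\pi^{-1}t)\llcorner K$ vanishes on all these boxes. By Dynkin's lemma it vanishes identically. By (W1), $\sigma^\pi(K)=0$. Inner regularity finishes the proof. ∎

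**Proof of Theorem A, part 1.** Fix $\Pi=(\pi_1,\dots,\pi_k)$ and write $\sigma=\sigma^\Pi$. Fix $i$, and let $\hat y$ denote the coordinates of $y$ other than $y_i$. Put
$$H_{\hat y}=\{p:\pi_j(p)=y_j\text{ for all }j\ne i\}.$$
For a.e. $\hat y$, the slice $A\cap H_{\hat y}$ is a finite-mass 1-chain. By (W2) and Lemma 9,
$$\int\sigma_y\,dy_i\ \text{ has direction }(0,\infty)\text{ with respect to }\pi_i,\quad\text{for a.e. }\hat y. \tag{7}$$

Let $E$ be $U$-null with respect to $\Pi$, where $e_i\in U$. Along a fragment in $H_{\hat y}$, we have $(\Pi\gamma)'=(\pi_i\gamma)'e_i$. Restricting an arbitrary fragment to $\gamma^{-1}(H_{\hat y})$, we see that $E\cap H_{\hat y}$ is $(0,\infty)$-null with respect to $\pi_i$.

The measure in (7) is concentrated on $H_{\hat y}$, so it vanishes on $E$. Integrating in $\hat y$ gives $\sigma(E)=0$. Thus $\sigma$ is $\Pi$-spanned.

By (5), $\mu_A$ is $(k+m)$-rectifiable if and only if every $\sigma^\Pi$ is. Apply Theorem C. ∎

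For nondecreasing functions of $r$, write $a(r)\asymp b(r)$ if there is $c\ge1$ such that $a(r)\le c\,b(cr)$ and $b(r)\le c\,a(cr)$ for all small $r$. This is an equivalence relation, and it is preserved under multiplication by $r$.

**Lemma 10.** *Let $\lambda$ be a measure on $\mathbb R^N$ with direction $(0,\infty)$ with respect to a coordinate function $\pi$, and let $\lambda_t$ be its slices. Then*
$$\lambda(B(p,r))\asymp r\,\lambda_{\pi(p)}(B(p,r))\qquad\text{for }\lambda\text{-a.e. }p.$$

*Proof.* By Lemma 2 and exhaustion, it suffices to consider points of a set $S$ with $\lambda\llcorner S\ll\nu_P$, where $P$ is a probability measure on some $\Gamma(K,[a,b],L)$ with $a>0$.

Reparametrize each fragment by $t=\pi\gamma$. Extend it affinely across the gaps, and parallel to the $\pi$-axis at both ends. This gives maps $\hat\gamma:\mathbb R\to\mathbb R^N$ with $\pi\hat\gamma(t)=t$ and a common Lipschitz constant $\hat L$. Put
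$$\hat\nu_t=\int\delta_{\hat\gamma(t)}\,dP(\gamma),\qquad\hat\nu=\int_{\mathbb R}\hat\nu_t\,dt .$$
The measure $\hat\nu$ is locally finite, and $\nu_P\ll\hat\nu$.

Let $t=\pi(p)$ and $c=1+\hat L$. If $\hat\gamma(t)\in B(p,r)$, then $\hat\gamma(t')\in B(p,cr)$ whenever $|t'-t|<r$. Conversely, if $\hat\gamma(t')\in B(p,r)$, then $|t'-t|<r$ and $\hat\gamma(t)\in B(p,cr)$. Hence
$$2r\,\hat\nu_t(B(p,r))\le\hat\nu(B(p,cr)),\qquad\hat\nu(B(p,r))\le2r\,\hat\nu_t(B(p,cr)). \tag{8}$$

Write $\lambda\llcorner S=w\hat\nu$ with $w$ Borel. By uniqueness of disintegration, $\lambda_t\llcorner S=w\hat\nu_t$ for a.e. $t$. Apply Besicovitch's differentiation and density theorems, both to the full measures and to almost every slice. For $\lambda$-a.e. $p\in S$, they give
$$\lim_{r\to0}\frac{\lambda(B(p,r))}{\hat\nu(B(p,r))}=\lim_{r\to0}\frac{\lambda_{\pi(p)}(B(p,r))}{\hat\nu_{\pi(p)}(B(p,r))}=w(p)\in(0,\infty).$$
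Together with (8), this proves the lemma. ∎

**Proof of Theorem A, parts 2 and 3.** Keep $\sigma=\sigma^\Pi$. For $0\le j\le k$, put
$$\sigma^{(j)}_y=\int\sigma_y\,dy_{j+1}\cdots dy_k .$$
This depends only on $y_1,\dots,y_j$. We have $\sigma^{(0)}_y=\sigma$ and $\sigma^{(k)}_y=\sigma_y$.

Let $j<k$. For a.e. $(y_1,\dots,y_j)$, the measure $\sigma^{(j)}_y$ is finite and is an integral of the measures in (7) with $i=j+1$. So it has direction $(0,\infty)$ with respect to $\pi_{j+1}$. Its slices are the measures $\sigma^{(j+1)}_y$. Lemma 10 gives
$$\sigma^{(j)}_{\Pi p}(B(p,r))\asymp r\,\sigma^{(j+1)}_{\Pi p}(B(p,r))\qquad\text{for }\sigma\text{-a.e. }p.$$
Here we may integrate over $(y_1,\dots,y_j)$ because the relation defines a Borel set of points $p$: it can be tested with rational radii and integer constants.

Chaining these $k$ relations yields
$$\sigma(B(p,r))\asymp r^k\sigma_{\Pi p}(B(p,r)).$$
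Since $\sigma\le\mu_A$, the ratio $\sigma(B(p,r))/\mu_A(B(p,r))$ has a positive finite limit $\sigma$-a.e. This proves part 2.

Consequently, at $\sigma^\Pi$-a.e. $p$, the upper $(k+s)$-density of $\mu_A$ and the upper $s$-density of $\sigma^\Pi_{\Pi p}$ are both zero, both positive and finite, or both infinite.

By the standard density theorems [Ma, Theorem 6.9], a measure on $\mathbb R^N$ is concentrated on a set of $\sigma$-finite $\mathcal H^\alpha$ measure exactly when its upper $\alpha$-density is positive almost everywhere. It is absolutely continuous with respect to $\mathcal H^\alpha$ exactly when that density is finite almost everywhere. Together with (5), this proves part 3. ∎
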